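\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\gt}{\tilde g}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ro}{\mathring{R}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\vt}{\vartheta}

\title[Nonuniqueness for the Ricci flow from bounded geometry]
{Nonuniqueness for the Ricci flow from initial metrics of bounded geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every sufficiently large dimension, we construct a complete metric of bounded curvature and positive injectivity radius which is the initial value of infinitely many smooth complete Ricci flows. The solutions agree until their curvature becomes unbounded and separate immediately afterward. We also show that if the initial curvature is allowed to grow at infinity, however slowly, then solutions can separate at time zero. Thus the strong uniqueness theorem for metrics of bounded geometry can be extended neither to all times nor to any rate of curvature growth.
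\end{abstract}
\maketitle

Let $(M^n,g_0)$ be a complete noncompact Riemannian manifold. We are concerned with the extent to which $g_0$ determines a solution to
\begin{equation}\label{eq:rf}
 \partial_t g(t)=-2\Rc(g(t)),\qquad g(0)=g_0.
\end{equation}
Solutions to \eqref{eq:rf} are understood to be smooth up to $t=0$ and complete at every time. Two basic results hold in all dimensions.

\begin{theorem}[Hamilton \cite{Ham}, Chen--Zhu \cite{CZ}; Huang--Peng \cite{HP}]\label{thm:known}
Let $g(t)$ and $\gt(t)$ be solutions to \eqref{eq:rf} on $M\times[0,T]$.
\begin{enumerate}
\item[(a)] If both have uniformly bounded curvature, they agree on $[0,T]$.
\item[(b)] If $\Rc(g_0)\ge -K$ and $\inj(g_0)\ge i_0>0$, they agree on $[0,\min\{T,\hat T\}]$ for some $\hat T=\hat T(n,K,i_0)>0$.
\end{enumerate}
\end{theorem}

Kotschwar \cite{Kot} gave an energy proof of (a) and extended it to certain solutions whose curvature grows quadratically in space. Lee \cite{Lee} extended it to solutions satisfying $|\Rm|\le C/t$. Statements like (b), in which nothing is assumed about the curvature at positive times, are called \emph{strong} uniqueness theorems. The first were proved by Chen \cite{Chen} in dimensions two and three. On surfaces, Topping \cite{Top15} proved strong uniqueness for all initial metrics and for all time.

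Two questions remain after Theorem \ref{thm:known}. First, a complete solution can stay smooth past the time at which its curvature becomes unbounded \cite{CW,GT}. Is it still determined by $g_0$ after that time, as it is on surfaces? Second, Kotschwar \cite{Kot} asked whether Chen's theorem extends to higher dimensions and to initial metrics whose curvature is allowed some growth. Part (b) settles the matter of the dimension for metrics of bounded geometry. Is any growth permissible?

We show that, in the absence of a sign condition on the curvature, the answer to both questions is no. Below, $r_0$ is the $g_0$-distance from a fixed point.

\begin{theorem}\label{thm:main}
There is an $n_0$ with the following property. Let $n\ge n_0$, and let $\omega:[0,\infty)\to(0,\infty)$ be nondecreasing. Then $M=\RR^{n-5}\times S^5$ carries a complete metric $g_0$ with
\begin{equation}\label{eq:initial}
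 |\Rm|_{g_0}\le\omega(r_0),\qquad \inj_{g_0}\ge\omega(r_0)^{-1/2},
\end{equation}
for which there are times $0\le T_*<T$ and infinitely many solutions to \eqref{eq:rf} on $M\times[0,T]$ such that:
\begin{enumerate}
\item[(a)] the solutions coincide on $[0,T_*]$ and are pairwise distinct at every $t\in(T_*,T]$;
\item[(b)] each has bounded curvature on $M\times I$ for every compact $I\subset[0,T]\setminus\{T_*\}$;
\item[(c)] $T_*=0$ if and only if $\omega$ is unbounded.
\end{enumerate}
\end{theorem}

When $\omega$ is constant, all derivatives of the curvature of our $g_0$ are bounded as well. So the time restriction in Theorem \ref{thm:known}(b) cannot be removed.

\begin{corollary}
For $n\ge n_0$, there is a complete $n$-manifold of bounded geometry of all orders on which \eqref{eq:rf} has infinitely many solutions. Each has bounded curvature on every time-slice but one.
\end{corollary}

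When $\omega$ is unbounded, even short-time uniqueness fails.

\begin{corollary}
For $n\ge n_0$ and any $\omega(r)\nearrow\infty$, there is a complete metric satisfying \eqref{eq:initial} for which \eqref{eq:rf} has infinitely many solutions which differ at all positive times.
\end{corollary}

Nonuniqueness occurs for solutions which attain their initial data in a weak sense \cite{Top12} and for solutions coming out of cones \cite{AK}. In Theorem \ref{thm:main} there is no singularity anywhere, and the ambiguity enters from spatial infinity.

The proof uses warped products whose fiber is a positive Einstein manifold. Their evolution depends on the fiber only through its dimension and Einstein constant, but their stability depends on its full curvature tensor. We first construct solutions in which the fiber shrinks to a very small size, lingers there, and recovers. We then arrange for infinitely many such events to occur at distant places and at times $t_k\searrow T_*$. Finally, we replace the round fiber by a very unstable Einstein metric. Each event now amplifies a perturbation by more than it loses in diffusing to the site of the next event. A perturbation can therefore arrive from infinity in finite time.

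Several ingredients have precedents. Our nearly singular solutions pass close to the Ricci-flat cones which model the singularities constructed by Stolarski \cite{Sto}; see also \cite{AK} and the high-dimensional examples of \cite{OAI}. The fibers are B\"ohm's metrics \cite{Bohm}, whose instability was studied by Gibbons, Hartnoll and Pope \cite{GHP}. Placing infinitely many nearly singular regions along an end follows \cite{CW,GT}. Weighting a Ricci--DeTurck perturbation by a power of the curvature scale follows \cite{BK}. Deducing nonuniqueness from a linear instability is a familiar strategy in fluid dynamics \cite{JS}.

We have not estimated $n_0$. Our examples do not address low dimensions, or short-time uniqueness from collapsed metrics of bounded curvature.

\section{Preliminaries}

We write $\Box=\partial_t-\Delta$, and $\Ro$ for the action of the curvature on symmetric two-tensors, with the sign for which $\Ro g=\Rc$. The Lichnerowicz Laplacian is
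\[
\Delta_Lh=\Delta h+2\Ro h-\Rc\circ h-h\circ\Rc.
\]

\subsection{Warped products}
Let $N=(S^5,g_N)$ satisfy $\Rc(g_N)=4g_N$. For a warped product $g=g_{\mc B}+b^2g_N$ over a base $\mc B$, put
\[
 B=b^2/8.
\]
The Ricci flow is equivalent to
\begin{equation}\label{eq:warped}
 \partial_tg_{\mc B}=-2\Rc(g_{\mc B})+10\,b^{-1}\nabla^2b,\qquad \Box\log B=-1/B,
\end{equation}
where $\Delta$ is the Laplacian of the total space. This system does not involve $g_N$. We may therefore construct a solution with round fiber and exchange the fiber afterward. Note that every $O(6)$-invariant metric on $\mc B\times S^5$ is a warped product with round fiber.

\begin{lemma}\label{lem:bohm}
The metric $g_N$ can be chosen so that the largest eigenvalue $\Lambda$ of $\Delta+2\Ro$ on symmetric two-tensors is as large as we please. If $\Lambda>8$, a corresponding eigentensor $h_N$ is trace-free and divergence-free.
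\end{lemma}

This is known (see \cite{Del} and compare \cite{GHP,Ver}); we recall the reason.

\begin{proof}
B\"ohm \cite{Bohm} constructed a sequence of Einstein metrics on $S^5$ with $\Rc=4g$ which converge in the Gromov--Hausdorff sense to
\[
dr^2+\tfrac13\sin^2r\,(g_{S^2}+g_{S^2}),\qquad 0<r<\pi.
\]
By the regularity theory for noncollapsed Einstein metrics, the convergence is smooth away from the two vertices (see also \cite[\S5]{Ver}). On the limit, let $\Pi$ be the difference of the orthogonal projections onto the two $S^2$ factors. For $h=\phi(r)\Pi$ with $\phi$ compactly supported,
\[
 \frac{\int\langle\Delta h+2\Ro h,h\rangle}{\int|h|^2}
 =\frac{\int(6\phi^2\sin^{-2}r-\phi'^2)\sin^4r\,dr}{\int\phi^2\sin^4r\,dr}.
\]
This is unbounded above, because $6$ exceeds the five-dimensional Hardy constant $9/4$. Transplanting test tensors proves the first claim.

On $N$ we have $\Delta_L=\Delta+2\Ro-8$. The trace and the divergence intertwine $\Delta_L$ with the nonpositive Laplacians on functions and one-forms. This proves the second claim.
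\end{proof}

From now on $\kappa=\Lambda/8>1$.

\begin{lemma}\label{lem:linear}
Let $g(t)=g_{\mc B}(t)+b^2g_N$ be a complete Ricci flow.
\begin{enumerate}
\item[(a)] If $\psi$ is a function on the base with $\Box\psi=\kappa\psi/B$, then $u=\psi b^2h_N$ is trace-free and divergence-free, and $\partial_tu=\Delta_Lu$.
\item[(b)] Suppose $1/B\le K$, and the corresponding metric with round fiber has $|\Rm|\le K$. Then, for all symmetric $h\in H^2$,
\[
 \int\langle\Delta h+2\Ro h,h\rangle\le\int\Big(\frac\kappa B+C(n)K\Big)|h|^2.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For a unit vertical vector $e_i$, we have $\nabla_i=D_i+A_i$. Here $D$ is the connection of the fiber and $A_i$ is the action of the infinitesimal rotation in the plane of $e_i$ and $\nabla\log b$, of size $|\nabla\log b|$.

Since $h_N$ is trace-free and divergence-free, so is $u$. Moreover $\sum A_iD_iu=0$ and $\sum A_iA_iu=-2|\nabla\log b|^2u$. The last term cancels the contribution of the second fundamental form of the fiber to $2\Ro u$. Hence $\Delta u+2\Ro u=(\Delta\psi+\Lambda b^{-2}\psi)b^2h_N$. The Ricci terms in $\Delta_Lu$ equal $\psi\,\partial_t(b^2)h_N$, which gives (a).

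For (b), split $h$ into vertical, mixed and horizontal parts $h^v$, $h^m$, $h^h$. The curvature of $g$ is that of $b^2g_N$, acting on $h^v$, plus terms bounded by $CK$. Also $|\nabla\log b|^2\le CK$. The operator $D$ preserves the splitting, while $A_i$ exchanges mixed and unmixed tensors. Integrating by parts over the fiber, we can therefore move the derivative in $\sum\langle D_ih,A_ih\rangle$ onto $h^m$ and absorb it in $|Dh^m|^2$. This gives $\int|\nabla h|^2\ge\int(|Dh^v|^2-CK|h|^2)$, and (b) follows from the definition of $\Lambda$.
\end{proof}

\subsection{Perturbations and local estimates}\label{ssec:deturck}
Suppose $\partial_t\bar g=-2\Rc(\bar g)+\mc E$. For $\gt=\bar g+h$, put $X^k=\gt^{ij}(\tilde\Gamma^k_{ij}-\bar\Gamma^k_{ij})$. The Ricci--DeTurck equation $\partial_t\gt=-2\Rc(\gt)+\mc L_X\gt$ reads, with respect to $\bar g$,
\begin{equation}\label{eq:deturck}
\begin{gathered}
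 \partial_th=\Delta_Lh+Q(h)-\mc E,\\
 Q(h)=(\gt^{ij}-\bar g^{ij})\nabla_i\nabla_jh+O(|\nabla h|^2+|\Rm||h|^2).
\end{gathered}
\end{equation}
If $\Phi_t$ is the flow of $-X$, then $\Phi_t^*\gt$ is a Ricci flow. For $|h|\le\varepsilon(n)$,
\begin{equation}\label{eq:hnorm}
 (\partial_t-\gt^{ij}\nabla_i\nabla_j)|h|^2\le4\langle\Ro h,h\rangle+C|\Rm||h|^3+C|\mc E||h|.
\end{equation}

We use the following standard facts \cite{Shi,Sim}. On a background of bounded geometry, a solution to \eqref{eq:deturck} with small smooth initial data exists as long as $\sup|h|\le\varepsilon(n)$. Such a solution satisfies the usual scale-invariant interior estimates on any parabolic ball on which the background has bounded geometry at the scale of the ball. That is, the derivatives of $h$ are bounded linearly by its $L^2$-mean, the derivatives of $\mc E$, and, if the ball meets the initial time, those of the initial data. We also use Shi's local curvature derivative estimates, which hold up to $t=0$ when the initial derivatives are bounded.

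The next lemma is a local form of the energy argument of \cite{Kot}.

\begin{lemma}\label{lem:energy}
Let $g(t)$ and $\gt(t)$, $t\in[0,T]$, $T\le1$, be Ricci flows which agree at $t=0$ on a relatively compact ball $B_{g(0)}(o,L)$, $L\ge4$. Suppose that on this ball both have bounded geometry of all orders. Then $|\nabla^j(g-\gt)|(o,t)\le C_je^{-L}$, where $C_j$ depends only on $j$, $n$ and the bounds.
\end{lemma}
\begin{proof}
Let $h$, $A$, $S$ be the differences of the metrics, connections and curvatures. By \cite[\S1.1]{Kot}, we have $|\partial_th|\le C|S|$, $|\partial_tA|\le C(|h|+|A|+|\nabla S|)$, and
\[
 |\partial_tS-\Delta S-\operatorname{div}U|\le C(|h|+|A|+|S|),\qquad |U|\le C(|h|+|A|).
\]
Let $r$ be the initial distance from $o$, and let $\zeta$ be a cutoff which falls from $1$ to $0$ on $L-1\le r\le L$. Put $\mc I=\int(|h|^2+|A|^2+|S|^2)\zeta^2e^{-\ell r}$. Integration by parts and volume comparison give $\mc I'\le C_\ell\,\mc I+C_\ell e^{(C-\ell)L}$. Since $\mc I(0)=0$, a large $\ell$ gives $\mc I\le Ce^{-4L}$. Now interpolate with the bounds on the higher derivatives of $h$.
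\end{proof}

\section{The case of a single nearly singular region}

In this section and the next, the fiber is round and the base is $\RR^d$, where $d=n-5$.

\begin{proposition}\label{prop:cell}
If $d$ is sufficiently large, there are positive constants $c$, $C$, $c_*$, $r_*$, $\Gamma$, $\epsilon_0$ such that the following holds. For all $T'\ge2$ and $\epsilon\in(0,\epsilon_0]$, there is a complete $O(d)$-invariant warped product solution on $[0,T']$ with the properties below. Here $r$ is the distance from the origin in the base at time $t$, and $\beta(t)$ is the value of $B$ at the origin.
\begin{enumerate}
\item[(a)] At $t=0$ the base is Euclidean, and $b$ belongs to a fixed compact family of smooth positive functions equal to $c_*r$ for $r\ge r_*$.
\item[(b)] At each time the base is $2$-bi-Lipschitz to $\RR^d$, and
\[
 B\ge\beta+cr^2,\qquad B|\Rm|+|\nabla B|^2/B+|\nabla^2B|\le C.
\]
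Moreover $2\langle\Ro h,h\rangle\le\Gamma|h|^2/B$, and $\Box B^{-\nu}\ge(2\Gamma+2)B^{-\nu-1}$ for $\nu=2\Gamma+3$.
\item[(c)] We have $|\beta'|\le C$ and $\min\beta=\beta(t^\circ)=\epsilon$ for some $t^\circ\in[\frac34,\frac54]$. Also $\beta\le2\epsilon$ for $|t-t^\circ|\le c\epsilon^{3/4}$.
\item[(d)] Put $\Xi(\tau)=1/\exp\exp\exp(C/\tau)$. If $\tau\in(0,1]$, $\epsilon<\Xi(\tau)$ and $|t-t^\circ|\ge\tau$, then $\beta(t)\ge c(1+t)\Xi(\tau)$.
\end{enumerate}
\end{proposition}

\subsection{Evolution equations}
Write the base metric as $ds^2+a^2g_{S^{d-1}}$, and put
\[
 \eta=\frac2{d-2},\qquad x=\frac{\eta a^2}4,\qquad p=a_s.
\]
The Ricci flow gives $\Box\log x=-1/x$ and
\[
\Box p=-\frac{2pp_s}a+\frac{(d-2)p(1-p^2)}{a^2}-\frac{5pb_s^2}{b^2}.
\]
While $p>0$, we use $(x,t)$ as coordinates. For the rest of this section, subscripts $t$ denote derivatives at fixed $x$. The functions $B$ and $p$ are smooth up to $x=0$, where $p=1$, and
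\[
 |\nabla f|^2=\eta p^2xf_x^2,\qquad \Box f=f_t-(1+\eta p^2)f_x-\eta p^2xf_{xx}.
\]
With $F=B_x-xB_x^2/B$ and $G=xB_x^2/B^2$, the flow becomes
\begin{align}
 p^{-2}(B_t-B_x+1)&=\eta xB_{xx}+\eta F,\label{eq:B}\\
 p^{-2}(p_t-p_x)&=\eta xp_{xx}+\frac{p^{-1}-p}{2x}-\frac54\eta pG.\label{eq:p}
\end{align}

The solution $B=x$, with $p$ constant, is a Ricci-flat cone. For small $\eta$, equation \eqref{eq:B} is nearly a transport equation, so we can prescribe $\beta$ approximately through the initial data.

Fix a smooth function $e$ on $[0,\infty)$ with $e(1)=0$, $-\frac14\le e'<0$ on $[0,1)$, $e'>0$ on $(1,\infty)$, and $e(x)=x$ for $x\ge4$. Fix a cutoff $\chi$ equal to $1$ on $[0,2]$ and $0$ on $[3,\infty)$, and put $e_\lambda=e+\lambda\chi$. We consider Shi's solution with initial data
\[
 p=1,\qquad B=x+e_\lambda(x),\qquad |\lambda|\le\lambda_0.
\]
It inherits the symmetries of its initial data by Theorem \ref{thm:known}(a). Define
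\[
 \rho=1+x+t,\qquad \vt=B/\rho,\qquad \Omega=(\rho B)^{-1/2}=\vt^{1/2}/B,
\]
\[
 W=B_t,\qquad Z=B_{tt},\qquad P=p_t,\qquad S=\eta^{-1/4}Bp_{tt}.
\]

We now fix some constants, all independent of $\eta$. Take $\lambda_0$ so small that $e_\lambda'\ge-\frac13$, that $e_\lambda$ has at most two zeros, and that, for some $\vt_0>0$,
\begin{equation}\label{eq:box}
 x+e_\lambda(x+t)\ge2\vt_0\rho\quad\text{outside}\quad\mc Q=\{x\le\tfrac14,\ \tfrac34\le t\le\tfrac54\}.
\end{equation}
At $t=0$, equations \eqref{eq:B} and \eqref{eq:p} give $Z=e_\lambda''+O(\eta/\rho)$ and $p_{tt}=O(\eta/\rho^2)$. Thus $Z^2+S^2\le C_0^2\Omega^2$ initially, for some $C_0\ge1$. Decrease $\vt_0$ so that $6\sqrt{C_0}\,\vt_0^{1/4}\le\frac12$, and so that the inequality in \eqref{eq:box} holds everywhere when $\lambda=\lambda_0$. Finally, put $K_0=\sup_{\lambda,x}e_\lambda'$ and $K=2(K_0+3)\vt_0^{-1/4}$.

\subsection{A priori estimates}
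Call $(\lambda,T')$ \emph{admissible} if the solution exists on $[0,T']$ and satisfies there
\begin{equation}\label{eq:boot}
\begin{gathered}
 \tfrac14\le B_x\le K,\qquad |W|\le K\vt^{1/4},\qquad Z^2+S^2\le4C_0^2\Omega^2,\\
 |1-p|\le\eta^{1/2}x/B,\qquad |P|\le\eta^{1/2}x\vt^{1/4}/B^2.
\end{gathered}
\end{equation}
Through the end of \S\ref{ssec:exist}, the constants $C$ and $O(\cdot)$ are independent of $\eta$, $\lambda$ and $T'$.

\begin{lemma}\label{lem:improve}
Let $\eta$ be sufficiently small. Suppose $(\lambda,T')$ is admissible, and either $T'\ge2$ or $\lambda=\lambda_0$. Then \eqref{eq:boot} holds with strictly better constants, $|p_x|\le C/B$, and
\begin{equation}\label{eq:track}
 |B-x-e_\lambda(x+t)|\le C\eta t.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:boot}, we have $x\le4B$ and $|p-1|\le4\eta^{1/2}$. The maximum principle applies to bounded functions on $[0,\infty)\times[0,T']$. No condition is needed at $x=0$, since the coefficient of $-f_x$ in $\Box f$ is positive.

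The function $D=B-x-e_\lambda(x+t)$ vanishes initially and satisfies $\Box D=O(\eta)$. This gives \eqref{eq:track}. Hence $\vt\le C$ everywhere, and $\vt>\vt_0$ outside $\mc Q$. If $\lambda=\lambda_0$, then $\vt>\vt_0$ everywhere.

\emph{Step 1: barriers.} Let $\phi=B^{-j}\rho^{-l}$ with $0\le j,l\le2$. Then $|\phi_x|\le C\phi/B$, and \eqref{eq:warped} gives $\Box\phi=(j+O(\eta))\phi/B$. Put
\[
\mc Pf=f_t-f_x-\eta p^2xf_{xx}+f/x.
\]
Since $\mc P(x\phi)=x(\Box\phi-\eta p^2\phi_x)$, we have
\begin{equation}\label{eq:barrier}
 \Box\phi\ge\frac\phi{2B},\qquad \mc P(x\phi)\ge\frac{x\phi}{2B}\qquad\text{if }j\ge1.
\end{equation}
We also have, at each fixed time and for any constant $A>0$,
\begin{equation}\label{eq:ode}
 |f_x+\eta p^2xf_{xx}|\le A\phi+\tfrac14|f_x|\ \text{ on }[0,\infty)\quad\Longrightarrow\quad|f_x|\le2A\phi.
\end{equation}
Indeed, $|f_x|<2A\phi$ at $x=0$. At a first point where, say, $f_x=2A\phi$, we would have $xf_{xx}\ge2Ax\phi_x\ge-CA\phi$, contradicting the hypothesis.

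\emph{Step 2: first derivatives.} By \eqref{eq:p} and \eqref{eq:boot}, $\mc P(1-p)=O(\eta x/B^2)$. So \eqref{eq:barrier} gives $|1-p|\le C\eta x/B$. Then \eqref{eq:p} and \eqref{eq:ode} give $|p_x|\le C\eta^{1/2}/B$.

Differentiating \eqref{eq:B} and \eqref{eq:p} in time, we obtain
\begin{align}
 Z-W_x-\eta p^2xW_{xx}&=\frac{2P}p(W-B_x+1)+\eta p^2F_t,\label{eq:W}\\
 P_t-P_x-\eta p^2xP_{xx}&=\frac{2P}p(P-p_x)-\frac{1+p^2}{2x}P-\frac54\eta p^2(pG)_t.\label{eq:P}
\end{align}
Here $F_t=(1-2xB_x/B)W_x+GW$. By \eqref{eq:W} and \eqref{eq:ode}, $|W_x|\le C\vt^{1/4}/B$. Consequently $|G_t|\le Cx\vt^{1/4}/B^3$, and \eqref{eq:P} gives $\mc PP=O(\eta x\vt^{1/4}/B^3)$. Initially $P=-\frac54\eta G$. Applying \eqref{eq:barrier}, and then \eqref{eq:ode}, we find
\[
 |P|\le C\eta x\vt^{1/4}/B^2,\qquad |P_x|\le C\vt^{1/4}/B^2.
\]
The last two bounds in \eqref{eq:boot} have now been improved.

\emph{Step 3: second derivatives.} Let $Y=p_{tt}$, so that $|Y|\le C\eta^{1/4}\Omega/B$. A second differentiation gives
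\begin{align*}
 \Box Z&=\eta p^2(F_{tt}-Z_x)+\frac{4P}p(Z-W_x)+\Big(\frac{2Y}p-\frac{6P^2}{p^2}\Big)(W-B_x+1),\\
 \Box Y+\frac{1+p^2}{2x}Y&=-\eta p^2Y_x+\frac{P^2}{px}-\frac54\eta p^2(pG)_{tt}+\frac{4P}p(Y-P_x)\\
 &\qquad+\Big(\frac{2Y}p-\frac{6P^2}{p^2}\Big)(P-p_x).
\end{align*}
We have
\[
 F_{tt}-Z_x=-\frac{2xB_x}BZ_x+GZ-\frac{2x}B\Big(W_x-\frac{B_xW}B\Big)^2
\]
and $(pG)_{tt}=O(x|Z_x|/B^2+\Omega/B^2)$. Using Step 2 and $(\vt^{1/4}/B)^2=\Omega/B$, we get
\begin{align*}
 |\Box Z|&\le C\eta\frac xB|Z_x|+C\eta^{1/4}\frac\Omega B,\\
 \Big|\Box Y+\frac{1+p^2}{2x}Y\Big|&\le C\eta|Y_x|+C\eta\frac x{B^2}|Z_x|+C\eta^{1/2}\frac\Omega{B^2}.
\end{align*}
Since $S=\eta^{-1/4}BY$ and $\Box B<0$, the second inequality implies
\[
 S\,\Box S\le-\frac{S^2}{2x}+C|S|\Big(\eta|S_x|+\eta^{3/4}\frac xB|Z_x|+\eta^{1/4}\frac\Omega B\Big).
\]
Now
\[
\tfrac12\Box(Z^2+S^2)=Z\,\Box Z+S\,\Box S-\eta p^2x(Z_x^2+S_x^2).
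\]
Absorbing the terms containing $Z_x$ and $S_x$ costs $C\eta S^2/x+C\eta^{1/2}(Z^2+S^2)/B$. Hence $\Box(Z^2+S^2)\le C\eta^{1/4}\Omega^2/B$. By \eqref{eq:barrier} with $\phi=\Omega^2$,
\[
 Z^2+S^2\le(C_0^2+C\eta^{1/4})\Omega^2.
\]

\emph{Step 4: the bound on $W$.} First consider a point where $\vt\ge\vt_0$. Over the preceding time interval of length $\min\{t,\eta^{1/2}\rho\}$, we have $\vt\ge\vt_0/2$. On that interval $|D|\le C\eta\rho$ and $|D_{tt}|\le C/\rho$. Also $D_t=O(\eta)$ at $t=0$. Interpolation gives $|D_t|\le C\eta^{1/2}$. Thus $-\frac12\le W\le K_0+1$ at the point.

Next consider a point $(x,t_1)$ where $\vt<\vt_0$. It lies in $\mc Q$, and $T'\ge2$. Here we use that $B$ stays positive in both directions of time, as in Glaeser's inequality for positive functions. Let $B_1$ and $W_1$ be the values at the point, and suppose $W_1^2>16C_0B_1^{1/2}$. Keep $x$ fixed and move $t$ in the direction in which $B$ decreases. Since $|Z|\le2C_0B^{-1/2}$, we continue to have
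\[
W^2\ge W_1^2-8C_0B_1^{1/2}\ge8C_0B_1^{1/2}.
\]
So $B$ reaches zero within time $B_1^{3/4}<\frac12$, which is impossible. Therefore $|W|\le6\sqrt{C_0}\,\vt^{1/4}\le\frac12$ at the point.

In both cases $|W|\le\frac12K\vt^{1/4}$ and $-\frac12\le W\le K_0+1$.

\emph{Step 5: the bound on $B_x$.} By \eqref{eq:B}, the quantity $B_x+\eta p^2xB_{xx}=1+W+O(\eta)$ lies in $[\frac25,K_0+3]$. The first-point argument used for \eqref{eq:ode} shows that $B_x$ lies in the same interval.
\end{proof}

\subsection{Existence}\label{ssec:exist}
For a solution as in Lemma \ref{lem:improve}, consider the sectional curvatures of the coordinate planes. Those involving a direction tangent to $S^{d-1}$ are
\[
 \frac{\eta(1-p^2)}{4x},\qquad-\frac{\eta pp_x}2,\qquad-\frac{\eta p^2B_x}{4B},
\]
and are $O(\eta/B)$. The others, $(1-b_s^2)/b^2$ and $-b_{ss}/b$, are $O(1/B)$, since $\eta xB_{xx}=O(1)$ by \eqref{eq:B}. The curvature operator is diagonal in this frame, so the norm of $\Ro$ is at most $\max_i\sum_j|K_{ij}|$. As $d\eta\le C$, we obtain $2\|\Ro\|\le\Gamma/B$ with $\Gamma$ \emph{independent of $d$}. Since $|\nabla B|^2\le C\eta B$, for small $\eta$ we have
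\[
 \Box B^{-\nu}=\nu B^{-\nu-1}\big(1-\nu|\nabla B|^2/B\big)\ge(2\Gamma+2)B^{-\nu-1}.
\]
The rest of Proposition \ref{prop:cell}(b) follows from \eqref{eq:boot} and these curvature bounds.

Admissibility is an open condition at pairs to which Lemma \ref{lem:improve} applies. Indeed, solutions of bounded curvature depend continuously on $\lambda$, and their existence time is lower semicontinuous. The initial decay $|\nabla^j\Rm|\le C_j\rho^{-1-j/2}$ persists on compact time intervals, by the maximum principle with weight a power of $\rho$. Consequently the ratios bounded in \eqref{eq:boot} differ from their initial values by $O(1/\rho)$ as $x\to\infty$, with constants locally uniform in $(\lambda,T')$. So these ratios vary continuously in the supremum norm.

Admissibility also passes to limits along which $\min\beta$ stays bounded below, because the curvature then stays bounded.

For $\lambda=\lambda_0$ we have $\vt>\vt_0$. Continuity in $T'$ shows that $(\lambda_0,T')$ is admissible for all $T'$. Now fix $T'\ge2$ and decrease $\lambda$. By \eqref{eq:track}, $\beta(1)\le\lambda+C\eta$, so admissibility must fail before $\lambda$ reaches $-\lambda_0/2$. It can fail only if $\min\beta$ comes arbitrarily close to zero. Hence $\min\beta$ takes every value $\epsilon\le\epsilon_0=\vt_0/2$, and the minimum occurs in $\mc Q$. Finally, $|\beta'|\le K\vt^{1/4}\le\min\{C,K\beta^{1/4}\}$. This proves (a)--(c).

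\subsection{Recovery}
It remains to prove (d). The function $E=B-x$ satisfies
\begin{equation}\label{eq:E}
 \mc LE=\frac{\eta p^2}BE,\qquad \mc L=\partial_t-v\,\partial_x-\eta p^2x\,\partial_x^2,
\end{equation}
where $v=1+\eta p^2-\eta p^2x(1+B_x)/B=1+O(\eta)$. We have $|E_t|\le C$ and $E(0,t)>0$, and $E\ge1$ for $x\ge4$. By Sturm's theorem \cite{Ang}, $E(\cdot,t)$ changes sign at most twice at every time. From here on, constants may depend on $\eta$.

\begin{lemma}\label{lem:spread}
Let $\tilde E=\pm E$, $0<\xi\le4$, $0<\tau\le1$, $y>0$ and $0\le y'\le1$. Suppose $\tilde E\ge-y'$ on $[0,\xi]\times\{s\}$ and $\tilde E\ge y$ on $\{\xi\}\times[s,s+\tau]$. Then
\[
\tilde E(0,s+\tau)\ge ye^{-C/\tau}-6\sqrt{y'}.
\]
\end{lemma}
\begin{proof}
We may assume $y'>0$. Put $\Psi=6y'/(x+\sqrt{y'})$. Then $\Psi>y'$ on $[0,4]$, and $\mc L\Psi\ge\Psi/(2(x+\sqrt{y'}))$. Since $x+|E|\le9B$, wherever $|E|\le\Psi$ we have
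\[
 \frac{\eta p^2|E|}B\le\frac{10\eta\Psi}{x+\Psi}<\mc L\Psi.
\]
A first-point argument shows that $\tilde E+\Psi>0$ on $[0,\xi]\times[s,s+\tau]$. It then follows from \eqref{eq:E} that $\mc L(\tilde E+\Psi)\ge0$ there.

For $\mu\ge1$, let
\[
H=\exp\Big(\mu\sqrt{x+\mu^{-2}}+\frac{\eta\mu^2}{16}(t-s)\Big).
\]
Then $\mc LH\le0$: use the drift term where $x\le\mu^{-2}$ and the diffusion term elsewhere. Take $\mu=64/(\eta\tau)$. Then $H\le e^{3\mu}$ at $t=s$, and $H\le e^{7\mu}$ throughout, while $H(0,s+\tau)\ge e^{4\mu}$. Now compare $\tilde E+\Psi$ with $ye^{-7\mu}(H-e^{3\mu})$.
\end{proof}

Let $s<t$ lie in $[\frac34,\frac54]$, and put $\tau=t-s$. We claim that
\begin{equation}\label{eq:either}
\max\{\beta(s),\beta(t)\}\ge\Xi(\tau).
\end{equation}
Apply Lemma \ref{lem:spread} to $E$ with $\xi=4$. Either $\beta(t)\ge\frac12e^{-C/\tau}$, and we are done, or $E(\xi_1,s)\le-y_1$ for some $\xi_1<4$, where $y_1=(e^{-C/\tau}/12)^2$.

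In the second case, $E(\xi_1,\cdot)\le-y_1/2$ on $[s-cy_1,s+cy_1]$. Apply the lemma to $-E$ on $[0,\xi_1]\times[s,s+cy_1]$. Since $\beta>0$, there must be a point $\xi_2<\xi_1$ with $E(\xi_2,s)\ge y_2$, where $y_2=e^{-C'/y_1}\le y_1$. If $\xi_2=0$, we are done.

Otherwise, $E(\xi_2,\cdot)\ge y_2/2$ on $[s-cy_2,s]$. At time $s-cy_2$, the signs of $E$ at $\xi_2$, $\xi_1$ and $4$ already account for two sign changes. So $E\ge0$ on $[0,\xi_2]$ at that time. A third application of the lemma gives $\beta(s)\ge e^{-C''/y_2}$. This proves \eqref{eq:either}.

Taking one of the two times to be $t^\circ$, and recalling that $\beta\ge\vt_0(1+t)$ outside $[\frac34,\frac54]$, we obtain (d). This completes the proof of Proposition \ref{prop:cell}.

\section{The case of infinitely many nearly singular regions}

Fix $d$ as in Proposition \ref{prop:cell}, and fix $\omega$. We now construct a solution in which the behavior described there occurs infinitely often.

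\subsection{The initial metric}
Given a large $R_1$, put
\[
 R_{k+1}=e^{\sqrt{R_k}},\qquad \epsilon_k=R_{k+1}^{-20},\qquad o_k=(R_k,0,\dots,0)\in\RR^d.
\]
Until the end of \S\ref{ssec:glue}, constants are independent of $k$ and $R_1$. We will use that any fixed number of iterated exponentials of $Ck^2$ is less than $R_k$ for all $k$, once $R_1$ is large.

Choose a smooth function $\hat b\ge c$ on $\RR^d$ with $\hat b(z)=c_*|z-o_k|$ for $r_*\le|z-o_k|\le R_k/2$, such that all derivatives of $\log\hat b$ of positive order are bounded. The metric $g_{\RR^d}+\hat b^2g_{S^5}$ has bounded geometry. Let $\hat g(t)$ be Shi's solution starting from it, on an interval $[0,T]$ with $T\le1$ independent of $R_1$. Define $t_0=T$ and, for $k\ge1$,
\[
 t_k=\frac T4\Big(\frac{\omega(0)}{\omega(k)}+\frac1k\Big),\qquad
 \delta_k=\frac T{12k(k+1)},\qquad J_k=[t_k-\delta_k,t_k+\delta_k].
\]
The gap between $J_{k+1}$ and $J_k$ has length at least $\delta_k$. The limit $T_*=\lim t_k$ is zero exactly when $\omega$ is unbounded.

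Take the solution of Proposition \ref{prop:cell} with $\epsilon=\epsilon_k$ and $T'=5k$. Rescale it parabolically by the factor $\mu_k=t_k/t^\circ\in[T/(5k),1]$, and center it at $o_k$ with its initial base equal to $\RR^d$. Call the result $g_k(t)$, $t\in[0,T]$, with associated functions $B_k$ and $\beta_k$. Thus $\min\beta_k=\beta_k(t_k)=\mu_k\epsilon_k$. By Proposition \ref{prop:cell}(d), for large $R_1$,
\begin{equation}\label{eq:quiet}
 \beta_j(t)\ge\frac1{\log\log R_{k+1}}\qquad\text{for } t\in(t_{k+1},t_k]\setminus J_j,\quad j\ge1,\ k\ge0.
\end{equation}
To see this, use $\tau=\delta_j$ if $j\le k+1$, and $\tau=\delta_{k+1}$ otherwise.

Let $\zeta_k(z)$ be a cutoff equal to $1$ for $|z-o_k|\le R_k/8$ and to $0$ for $|z-o_k|\ge R_k/4$. Put
\[
 \bar g(t)=\hat g(t)+\sum_k\zeta_k\,(g_k(t)-\hat g(t)).
\]
Then $\bar g(0)=g_{\RR^d}+b_0^2g_{S^5}$, where $b_0=\hat b$ outside the balls $|z-o_k|\le r_*$. In the $k$th ball, $b_0^2\ge c\mu_k\ge c/\omega(k)$, and $b_0$ is a rescaling of a member of a fixed compact family. Hence, for any fixed fiber $g_N$, the metric
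\begin{equation}\label{eq:g0}
 g_0=g_{\RR^d}+b_0^2g_N
\end{equation}
satisfies $|\nabla^j\Rm|\le C_j\omega(r_0)^{1+j/2}$ and $\inj\ge c\,\omega(r_0)^{-1/2}$, with constants depending also on $g_N$. Since $\omega$ is nondecreasing, a large constant multiple of $g_0$ satisfies \eqref{eq:initial}. It therefore suffices to prove the remaining assertions of Theorem \ref{thm:main} for \eqref{eq:g0}.

\subsection{Correction to an exact solution}\label{ssec:glue}
At fixed points of the manifold, $|\partial_tB_k|\le C$. So there is a constant $r_1$ such that $B_k\ge1$ for $|z-o_k|\ge r_1/2$. Call $\{|z-o_k|\le r_1\}$ the $k$th \emph{core}. By Shi's estimates, $\bar g$ has bounded geometry outside the cores, and it has bounded geometry at the scale $\sqrt{B_k}$ in the $k$th core.

The error $\mc E=\partial_t\bar g+2\Rc(\bar g)$ is supported in the shells $R_k/8\le|z-o_k|\le R_k/4$. By Lemma \ref{lem:energy}, it satisfies $|\nabla^j\mc E|\le C_je^{-R_k/20}$ there.

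\begin{proposition}\label{prop:glue}
Given $\varepsilon>0$, if $R_1$ is large, then \eqref{eq:deturck} has an $O(6)$-invariant smooth solution on $M\times[0,T]$ with $h(0)=0$ and
\[
(1+|\Rm|)|h|+|\nabla h|+|\nabla^2h|\le\varepsilon.
\]
\end{proposition}
\begin{proof}
First keep only finitely many terms in the sum defining $\bar g$, so that the background has bounded geometry.

Choose $\Theta>0$ equal to $B_k^{-\nu}$ in the $k$th core and to $1$ outside the balls $|z-o_k|\le2r_1$. We can arrange that $\log\Theta$ and its derivatives are bounded outside the cores. Choose $w(z)$ comparable to $e^{-|z|/100}$ and constant on each core, with $\log w$ having bounded first and second derivatives. Put
\[
 \Psi=e^{-R_1/20}e^{At}\,w\,\Theta.
\]
For large $R_1$, we have $|\mc E|^2\le\Psi$.

Let $\tilde\Box=\partial_t-\gt^{ij}\nabla_i\nabla_j$, and suppose $\sup|h|$ is small. In the $k$th core, \eqref{eq:hnorm} and Proposition \ref{prop:cell}(b) give
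\[
 \tilde\Box|h|^2\le\frac{2\Gamma+1}{B_k}|h|^2,\qquad \tilde\Box\Psi\ge\frac{2\Gamma+1}{B_k}\Psi.
\]
Outside the cores, $\tilde\Box|h|^2\le C|h|^2+|\mc E|^2$, while $\tilde\Box\Psi\ge C\Psi+|\mc E|^2$ if the constant $A$ is large. By the maximum principle, $|h|^2\le\Psi$.

Now $B_k\ge\mu_k\epsilon_k\ge e^{-21\sqrt{R_k}}$, so $\Psi\le Ce^{-R_1/20}e^{-|z|/200}$. Thus $h$ stays small and exists on $[0,T]$. The interior estimates at the scale $\min\{\sqrt{B_k},1\}$ lose only powers of $e^{\sqrt{R_k}}$. They give the stated bound, along with local bounds of all orders. The solution is invariant by uniqueness. Finally, let the number of terms tend to infinity and pass to a subsequential limit.
\end{proof}

The DeTurck field $X$ is invariant, and so descends to the base. It is smooth, and it is bounded in the Euclidean metric outside the cores. Hence its flow exists on $[0,T]$. Pulling back, we obtain a complete warped product Ricci flow
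\[
g(t)=\Phi_t^*(\bar g+h),\qquad g(0)=\bar g(0).
\]
We take $\varepsilon$ so small that its function $B$ agrees with that of $\Phi_t^*\bar g$ to within a factor of $1.001$.

If $T_*>0$, then $\mu_k\ge c$. Proposition \ref{prop:cell}(d) then bounds $\beta_k$ from below on $[0,t]$, uniformly in $k$, for each $t<T_*$. So $g$ has bounded curvature on these intervals.

\subsection{A remark on the choice of scales}
The $k$th region tolerates errors of the size of a power of $\epsilon_k$, while its neighbors disturb it by only $e^{-cR_k}$. This is why the gluing succeeds. On the other hand, once the fiber has been exchanged, the region amplifies the unstable mode by roughly $\exp(\kappa\int dt/\beta_k)$, and this integral is at least $c\epsilon_k^{-1/4}=cR_{k+1}^5$. The loss in traveling from $o_{k+1}$ to $o_k$ is at worst $\exp(-CR_{k+1}^3)$. The two requirements are compatible because the solutions of Proposition \ref{prop:cell} linger for a time much longer than their natural time scale $\epsilon$.

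\subsection{Reduction to a general nonuniqueness theorem}
We record the properties of $g(t)$ which we will use.

\begin{proposition}\label{prop:reduce}
There are a function $V:(T_*,T]\to[1,\infty)$, a measurable set $\mc A\subset(T_*,T]$, a locally Lipschitz curve $\gamma(t)$ in the base, and a constant $C$, such that on $(T_*,T]$:
\begin{enumerate}
\item[(H1)] $1/V$ is Lipschitz, and $\sigma(t)=\int_t^TV\to\infty$ as $t\searrow T_*$.
\item[(H2)] $VB\ge0.99$ and $|\Rm|\le CV$, and the base has injectivity radius at least $C^{-1}V^{-1/2}$.
\item[(H3)] $|\dot\gamma|^2\le CV$. For $t\in\mc A$, we have $VB\le1.01$ at $\gamma(t)$, and $VB\ge100$ outside the ball of radius $CV^{-1/2}$ about $\gamma(t)$.
\item[(H4)] $\int_{[t,T]\setminus\mc A}V\le\sigma(t)/100+C$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\theta=R_{k+1}^{-3}$ on $(t_{k+1},t_k]$. Define
\[
 1/V=\min\{\theta,\ \inf_j\beta_j\},\qquad \mc A=\{t:\inf_j\beta_j(t)\le\theta(t)\}.
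\]
The $\beta_j$ are uniformly Lipschitz. At $t_k$, where $\theta$ jumps, $\beta_k$ is smaller than both values of $\theta$. So $1/V$ is Lipschitz.

For $t\in(t_{k+1},t_k]$ and $k\ge1$, Proposition \ref{prop:cell}(c) gives
\[
\sigma(t)\ge\int_{t_k}^T\frac{dt'}{\beta_k}\ge c\epsilon_k^{-1/4}=cR_{k+1}^5,
\qquad\text{whereas}\qquad \int_t^T\frac{dt'}\theta\le R_{k+1}^3.
\]
This proves (H1) and (H4).

The base of $\bar g$ is locally uniformly bi-Lipschitz to Euclidean space, and hence noncollapsed. So (H2) follows from Propositions \ref{prop:cell}(b) and \ref{prop:glue}.

Let $\bar\gamma=o_k$ on $J_k$, and $\bar\gamma=o_1$ after $J_1$. At the start of the gap between $J_{k+1}$ and $J_k$, the $\bar g$-distance from $o_{k+1}$ to $o_k$ is at most $CR_{k+1}$. By \eqref{eq:quiet}, lengths change during the gap by a factor of at most $(\log R_{k+1})^C$. So $\bar\gamma$ can travel from $o_{k+1}$ to $o_k$ during the gap with speed at most $R_{k+1}^{3/2}\le V^{1/2}$. Put $\gamma(t)=\Phi_t^{-1}(\bar\gamma(t))$. Since $X$ is bounded, $|\dot\gamma|^2\le CV$.

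By \eqref{eq:quiet}, $\mc A\subset\bigcup J_k$. On $\mc A\cap J_k$ we have $V=1/\beta_k$, and $VB\ge100$ outside the $k$th core. Inside that core, $B_k\ge\beta_k+cr^2$. This proves (H3).
\end{proof}

Theorem \ref{thm:main} is now a consequence of the result of the next section.

\section{A nonuniqueness theorem for warped products}

\begin{theorem}\label{thm:general}
Let $g_{\mc B}(t)+b^2g_{S^5}$ be a smooth complete Ricci flow on $[0,T]$ which satisfies (H1)--(H4) for some $T_*\in[0,T)$. Then there is an Einstein metric $g_N$ on $S^5$ such that
\[
g(t)=g_{\mc B}(t)+b^2g_N
\]
is one of infinitely many smooth complete Ricci flows on $[0,T]$ which coincide on $[0,T_*]$ and are pairwise distinct at every later time. Each has bounded curvature on $[t,T]$ for every $t>T_*$.
\end{theorem}

\begin{proof}
We choose $g_N$ from Lemma \ref{lem:bohm}, with $\kappa$ large. Constants $C$ are independent of $g_N$, while constants $C_N$ may depend on it. We write $\|\cdot\|$ for the $L^2$-norm on $(M,g(t))$, where $M=\mc B\times S^5$ and $n=\dim M$.

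By (H1), $1/V\to0$ at $T_*$ and $|V'|\le CV^2$. Hence $V\le Ce^{C\sigma}$, and $V$ and $\sigma$ change by a bounded factor and a bounded amount, respectively, over time intervals of length $c/V$. By (H2), $|\Rc|+|\nabla\log B|^2\le CV$. With Shi's estimates, $g$ has bounded geometry at the scale $V^{-1/2}$, with constants $C_N$.

\emph{Step 1: a linear solution.} We construct $\psi\ge0$ on $\mc B\times(T_*,T]$ with
\begin{equation}\label{eq:psi}
 \Box\psi=\kappa\psi/B,\qquad\psi(\gamma(T),T)=1,\qquad\|\psi(t)\|\le C_Ne^{-0.9\kappa\sigma(t)}.
\end{equation}

Let $\varrho=\delta^{-1}V^{1/2}d_t(\cdot,\gamma(t))$ on the base. Here $\delta$ is so small that $\{\varrho\le1\}$ lies well within the injectivity radius, and that $VB\le1.02$ on this set when $t\in\mc A$. On this set, $|\Box\varrho^2|\le CV$. So the function $\varphi=(1-\varrho^2)_+^2$ satisfies, on its support,
\[
 \Box\varphi\le CV(1-\varrho^2)-8\delta^{-2}V\varrho^2\le C_1V\varphi.
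\]
Therefore
\begin{equation}\label{eq:sub}
\varphi\exp\int^t\Big(\frac\kappa{1.02}\mathbf 1_{\mc A}-C_1\Big)V
\end{equation}
is a weak subsolution of the equation in \eqref{eq:psi}.

By (H1) and (H4), there are times $s\in\mc A$ arbitrarily close to $T_*$. For such an $s$, let $\psi_s$ be the bounded solution on $[s,T]$ whose initial value is a multiple of $\varphi(\cdot,s)$, normalized by $\psi_s(\gamma(T),T)=1$. Compare $\psi_s$ with a multiple of \eqref{eq:sub} on $[t,T]$. Using (H4), for large $\kappa$ we obtain
\[
 \inf_{\{\varrho\le1\}}\psi_s(\cdot,t)\le C_Ne^{-(0.97\kappa-C_1)\sigma(t)}\le C_Ne^{-0.95\kappa\sigma(t)}.
\]
The same comparison on $[s,T]$ gives $\sup\psi_s(\cdot,s)\le C_Ne^{-0.95\kappa\sigma(s)}$.

Now apply the parabolic Harnack inequality at the scale $V^{-1/2}$, between the times $t$ and $t+c/V(t)$. If $t-s\le c/V$, use the maximum principle instead. By (H3), we find
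\[
 \psi_s\le C_Ne^{-0.95\kappa\sigma(t)}\quad\text{on }\{VB<100\},\qquad t\in\mc A\cap[s,T_1],
\]
where $T_1<T$ is a fixed time close to $T$. For these $t$, the set $\{VB<100\}$ has bounded volume in $M$. The energy identity therefore gives, on $[s,T_1]$,
\[
 \frac d{dt}\|\psi_s\|\le\Big(\frac\kappa{100}+C+2\kappa\mathbf 1_{\mc A^c}\Big)V\|\psi_s\|+C_NVe^{-0.95\kappa\sigma}.
\]
By (H4), the coefficient of $\|\psi_s\|$ has integral at most $0.04\kappa\sigma(t')+C_N$ over any interval $[t',t]$. Since $\sigma'=-V$, integration gives $\|\psi_s(t)\|\le C_Ne^{-0.9\kappa\sigma(t)}$. This bound extends to $[T_1,T]$, where the coefficients of the equation are bounded. A subsequential limit as $s\searrow T_*$ satisfies \eqref{eq:psi}.

Put $u=\psi b^2h_N$. By Lemma \ref{lem:linear}(a), $\partial_tu=\Delta_Lu$.

\emph{Step 2: the nonlinear equation.} For small $\alpha>0$ and $s>T_*$, solve \eqref{eq:deturck} with background $g$, with $\mc E=0$, and with $h(s)=\alpha u(s)$. Put $f=h-\alpha u$. Consider the maximal interval on which $|h|\le\varepsilon(n)$ and $\|f\|\le\alpha e^{-0.9\kappa\sigma}$.

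On this interval $\|h\|\le C_N\alpha e^{-0.9\kappa\sigma}$. Apply the interior estimates at the scale $V^{-1/2}$, first to $u$ and then to $h$, and sum them over a cover by balls of that size. This gives
\begin{equation}\label{eq:hsmall}
 \sum_{j\le2}\big(\sup|\nabla^jh|+\|\nabla^jh\|\big)\le C_N\alpha V^ne^{-0.9\kappa\sigma}.
\end{equation}
As $V\le Ce^{C\sigma}$, it follows for large $\kappa$ that $\|Q(h)\|\le C_N\alpha^2Ve^{-1.7\kappa\sigma}$.

We have $\partial_tf=\Delta_Lf+Q(h)$ and $f(s)=0$. By Lemma \ref{lem:linear}(b) and (H2),
\[
 \frac d{dt}\|f\|\le1.1\kappa V\|f\|+C_N\alpha^2Ve^{-1.7\kappa\sigma}.
\]
Multiplying by $e^{1.1\kappa\sigma}$ and integrating, we obtain
\begin{equation}\label{eq:f}
 \|f\|\le C_N\alpha^2e^{-1.7\kappa\sigma}.
\end{equation}
For $\alpha$ small, independently of $s$, the bounds \eqref{eq:hsmall} and \eqref{eq:f} improve both defining conditions of the interval. So $h$ exists on $[s,T]$.

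Let $s\searrow T_*$ along a subsequence. We obtain a solution $h_\alpha$ on $(T_*,T]$ satisfying \eqref{eq:hsmall} and \eqref{eq:f}. By \eqref{eq:hsmall}, it tends to zero in $C^2$ as $t\searrow T_*$. Extend it by zero to $[0,T_*]$. Since $g$ is smooth on $M\times[0,T]$, local parabolic regularity shows that the extension is smooth. The same local estimates show that, on compact subsets of $M\times[0,T]$,
\begin{equation}\label{eq:expand}
 h_\alpha=\alpha u+O(\alpha^2)\quad\text{in every }C^j,
\end{equation}
where $u$ is also extended by zero.

\emph{Step 3: removing the gauge.} The DeTurck field of $g+h_\alpha$ satisfies
\[
 |X|_{g(T)}\le e^{C\sigma}|X|_{g(t)}\le C_Ne^{C\sigma}V^ne^{-0.9\kappa\sigma}\le C_N.
\]
Since $g(T)$ is complete, $-X$ generates diffeomorphisms $\Phi_t$ with $\Phi_t=\operatorname{id}$ for $t\le T_*$. Then $g_\alpha=\Phi_t^*(g+h_\alpha)$ is a smooth complete Ricci flow which equals $g$ on $[0,T_*]$. By \eqref{eq:hsmall}, it has bounded curvature on $[t,T]$ for each $t>T_*$.

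The part of $X$ which is linear in $h$ is $\operatorname{div}h-\frac12\nabla\operatorname{tr}h$, and this vanishes for $h=u$. By \eqref{eq:expand}, $X=O(\alpha^2)$ locally in every $C^j$. Hence, on compact sets,
\[
 g_\alpha(T)=g(T)+\alpha u(T)+O(\alpha^2).
\]
Since $u(T)\not\equiv0$, the metrics $g_\alpha(T)$ with $\alpha=2^{-i}$ and $i$ large are distinct from one another and from $g(T)$. If two of these solutions agreed at some time $t>T_*$, they would agree at $T$ by Theorem \ref{thm:known}(a). They are therefore distinct at every $t\in(T_*,T]$.
\end{proof}

\end{document}
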